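\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\M}{\mathbb{M}}
\newcommand{\BX}{\mathbb{X}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
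\newcommand{\CT}{\mathcal{T}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Bdr}{B_{\mathrm{dR}}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pos}{pos}

\title[The integral fiber product formula]{The integral fiber product formula for Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

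\begin{abstract}
Let $(G,X)$ be a Shimura datum of abelian type, $p$ any prime and $\G$ any parahoric model of $G_{\Q_p}$. We show that the fiber product over $\Bun_G$ of the Igusa stack with the stack of $\G$-shtukas is represented by the whole canonical integral model, including its points of bad reduction. (If the center of $G$ is not cuspidal, it is an explicit gerbe over this model.) We also compactify the Igusa stack, and show that the coarse quotient of the resulting fiber product is the minimal compactification of the integral model, as conjectured by Zhang. This completes the proof of Scholze's fiber product conjecture in abelian type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: the integral fiber product conjecture}

The question behind this paper is whether the integral model of a Shimura variety can be rebuilt from its generic fiber and a purely local object. Along one Newton stratum there is a classical formula of this kind. By the work of Rapoport--Zink and Mantovan, the completed model is a quotient of the product of a Rapoport--Zink space and an Igusa variety. Scholze's fiber product conjecture, written down and first studied by Zhang \cite{Zha}, predicts one formula for all strata at once. The Igusa varieties should fit into a stack over the moduli of $G$-bundles on the Fargues--Fontaine curve, and the pullback of this stack to the moduli of shtukas should be the integral model.

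We prove this for Shimura varieties of abelian type, at every prime and every parahoric level, together with the corresponding formula for minimal compactifications. Roughly speaking, the formula holds because both of its sides are normal. We show that the fiber product has a topological form of this property. This allows us to pass from the Siegel case to all other cases by normalizations and finite quotients.

\subsection{The conjecture}
Let $(G,X)$ be a Shimura datum with Hodge cocharacter $\mu$, and let $E$ be the completion of its reflex field at a place above $p$. Let $\G$ be a parahoric model of $G_{\Q_p}$. Put $K_p=\G(\Z_p)$ and $K=K_pK^p$, with $K^p\subset G(\Af^p)$ neat. We write $\Sh_K\subset\Sh_K^*$ for the Shimura variety over $E$ and its minimal compactification, and $\sS_K\subset\sS_K^*$ for their canonical models over $\CO_E$ in the sense of Pappas--Rapoport \cite{PR}, cf.\ \cite{MW}. At infinite level at $p$ we have diamonds
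\[\CS_{K^p}^\circ\subset\CS_{K^p}\subset\CS_{K^p}^*,\]
the first being the good reduction locus. Let $\Gr=\Gr_{G,\mu^{-1}}$ be the Schubert cell which receives the Hodge--Tate period map $\pi_{HT}$. Let $\Sht_{\G,\mu}$ be the stack over $\Spd\CO_E$ of $\G$-shtukas bounded by $\mu$. Its generic fiber is $[\Gr/\ul{K_p}]$, and it maps to the image $\Bun_{G,\mu^{-1}}$ of the Beauville--Laszlo map $\Gr\to\Bun_G$.

\begin{conj}[{Scholze, Zhang; \cite[Conjecture 1.1]{Zha}}]\label{conj}
There are small v-stacks $\Igs_{K^p}$ over $\Bun_G$ with the following properties.
\begin{enumerate}[leftmargin=1cm]
\item (Cartesian diagram) $\Igs_{K^p}\times_{\Bun_G}\Gr\cong\CS_{K^p}$ over $\Gr$.
\item (Hecke action) The action of $G(\Af)$ descends to the system $\{\Igs_{K^p}\}$, with $G(\Q_p)$ acting trivially.
\item (Minimal compactification) There are compactifications $\Igs_{K^p}\subset\Igs^*_{K^p}$ over $\Bun_G$ with $\Igs^*_{K^p}\times_{\Bun_G}\Gr\cong\CS^*_{K^p}$.
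\item (Integral model) The big diamond of $\sS_K$ sits in a cartesian diagram
\[\begin{tikzcd}
\sS_K^\Diamond\ar[r]\ar[d]&\Sht_{\G,\mu}\ar[d]\\
\Igs_{K^p}\ar[r]&\Bun_G.
\end{tikzcd}\]
\item[$(4^*)$] (Compactified integral model) The coarse quotient of $\Igs^*_{K^p}\times_{\Bun_G}\Sht_{\G,\mu}$ is $\sS_K^{*,\Diamond}$.
\item (Functoriality) All of this is functorial in the Shimura datum.
\end{enumerate}
\end{conj}

Part $(4^*)$ is proposed in a footnote to the discussion of the conjecture in \cite{Zha}. For unramified PEL data of type AC at hyperspecial level, \cite[Theorem 1.3]{Zha} gives (1), (2) and (4) on the good reduction locus. There $\Igs_{K^p}$ is replaced by an open substack $\Igs^\circ_{K^p}$, and $\sS_K^\Diamond$ by the small diamond $\sS_K^\diamond$. The same theorem gives (3) if the boundary has codimension at least two.

Daniels--van Hoften--Kim--Zhang \cite{DHKZ1} extended the statements on the good reduction locus to Hodge type. Kim \cite{Kim} proved that Igusa stacks are unique and functorial, and removed the restriction to good reduction from (1) and (2). Parts (1), (2) and (5) are now known in abelian type \cite{DHKZ2}, where the integral diagram is left as a conjecture. The boundary of Zhang's compactification is studied by Caraiani--Hamann--Zhang \cite{CHZ}. Mao and Wu \cite{MW} showed that $\sS_K$ and $\sS_K^*$ exist in abelian type at all primes, and constructed the top arrow in (4). To our knowledge, neither (4) nor $(4^*)$ has been established for any non-compact Shimura variety.

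\subsection{Main results and organization}
Let $Z_G$ be the center of $G$, and let $Z_K\subset K_p$ be the projection of $\overline{Z_G(\Q)}\cap K$. Then $\CS_{K^p}\to\Sh_K^\Diamond$ is a torsor under $K_p/Z_K$. The group $Z_K$ is trivial exactly when $Z_G$ is \emph{cuspidal}, i.e.\ when $Z_G(\Q)$ is discrete in $Z_G(\Af)$. This is always the case in Hodge type and for adjoint groups. We put
\[\CF_K^?=\Igs^?_{K^p}\times_{\Bun_G}\Sht_{\G,\mu},\qquad ?\in\{\circ,\emptyset,*\}.\]

\begin{theorem}\label{main}
Let $(G,X)$ be of abelian type, $p$ any prime, $\G$ any parahoric model, and $K^p$ neat.
\begin{enumerate}[leftmargin=0.8cm]
\item The Igusa stack is open in a v-stack $\Igs^*_{K^p}$, proper over $\Bun_{G,\mu^{-1}}$, whose pullback to $\Gr$ is $\CS^*_{K^p}$.
\item The projection $[\CS^*_{K^p}/\ul{K_p}]\to\Sh_K^{*,\Diamond}$ extends uniquely to a map
\[\rho:\CF_K^*\to\sS_K^{*,\Diamond},\]
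which identifies $\sS_K^{*,\Diamond}$ with the coarse quotient of $\CF_K^*$.
\item We have $\rho^{-1}(\sS_K^\Diamond)=\CF_K$ and $\rho^{-1}(\sS_K^\diamond)=\CF_K^\circ$. Over $\sS_K^\Diamond$ the map $\rho$ is a gerbe banded by $\ul{Z_K}$. In particular, if $Z_G$ is cuspidal, then
\[\sS_K^\Diamond\cong\Igs_{K^p}\times_{\Bun_G}\Sht_{\G,\mu},\qquad
\sS_K^\diamond\cong\Igs^\circ_{K^p}\times_{\Bun_G}\Sht_{\G,\mu}.\]
\item These constructions are $G(\Af^p)$-equivariant, and functorial for morphisms of Shimura data which extend to the parahoric models.
\end{enumerate}
\end{theorem}

Thus all of Conjecture \ref{conj} holds for data of abelian type with cuspidal center. The condition on the center is necessary: without it, part (4) of the conjecture already fails on the generic fiber, by the same gerbe.

In Section \ref{sec:normal} we introduce our substitute for normality. It asks that sections of proper maps with profinite fibers extend uniquely from the generic fiber. In Section \ref{sec:sht} we prove the main local result, which holds for every reductive group.

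\begin{theorem}[Theorem \ref{thm:ext}]
For every small v-stack $I$ over $\Bun_G$, the stack $I\times_{\Bun_G}\Sht_{\G,\mu}$ has this extension property.
\end{theorem}

The proof is a version in families of Gleason's correspondence between tubular neighborhoods in moduli of shtukas and in local models \cite{Gle}.

In Section \ref{sec:min} we construct $\Igs^*_{K^p}$ by extending Kim's uniformization map over the boundary. Section \ref{sec:siegel} treats the Siegel case. It combines Zhang's description of $\Igs^*_{K^p}$ as a relative affinization with an analysis of toroidal Igusa varieties modeled on \cite{CS}.

Section \ref{sec:ab} deduces the general case. We show there directly that the fiber products are representable, using no integral model of a Shimura variety other than the Siegel one. This carries out, in abelian type, the suggestion of \cite{Zha} to construct integral models from Igusa stacks. The known canonical models enter only at the end, when we identify them with ours.

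\begin{remark}
We do not prove Conjecture \ref{conj} beyond abelian type. The results of Sections \ref{sec:normal} and \ref{sec:sht} are general, but our proof of representability needs a datum of Hodge type with the same adjoint datum.
\end{remark}

\subsection{Example of a cusp of the modular curve}
Near a cusp, $\sS_K^{*,\Diamond}$ is a disc over $\Spd\breve\Z_p$ with coordinate $q$. The points with $p=0$ and $0<|q|<1$ lie neither in the generic fiber nor in $\sS_K^\diamond$, so the earlier fiber product formulas do not see them.

A compatible system of roots $q^{1/p^n}$ identifies the $p$-divisible group of the Tate curve with $\mu_{p^\infty}\times\Q_p/\Z_p$, which extends over $q=0$. Changing the roots by an element of $\Z_p(1)=\Hom(\Q_p/\Z_p,\mu_{p^\infty})$ changes this identification by a unipotent automorphism. Where $q\neq0$, the group $\Z_p(1)$ acts freely on the roots, so the shtuka descends. At $q=0$ it fixes the roots, and in characteristic zero it acts nontrivially on the shtuka. Hence the universal shtuka does not extend to $\sS_K^{*,\Diamond}$, and the coarse quotient in Theorem \ref{main}(2) cannot be omitted.

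\section*{Notations and conventions}
\begin{itemize}[leftmargin=0.7cm]
\item All v-stacks are small. The \emph{coarse quotient} $X^c$ is the sheafification of the presheaf of isomorphism classes of $X$. A substack is \emph{dense} if it lies in no closed substack other than $X$.
\item A \emph{geometric point} is a map from $\Spa C=\Spa(C,\CO_C)$, with $C$ algebraically closed. We enlarge $C$ whenever convenient.
\item Proper maps are as in \cite[Section 18]{Sch17}, so they are $0$-truncated. A proper map has closed image. It is surjective, resp.\ an isomorphism, once it is so on geometric points \cite[Lemmas 12.5, 12.11]{Sch17}.
\item A \emph{product of points} is an affinoid perfectoid $\Spa(R,R^+)$ with $R^\circ=\prod_i\CO_{C_i}$ and $R^+$ arbitrary. These form a basis of the v-topology. The union of the points $\Spa C_i$ is dense in such a space.
\item For $X$ over $\Spd\Z_p$ we write $X_\eta$ for the generic fiber and $\CO^\sharp$ for the untilted structure sheaf. For a separated $\Z_p$-scheme $\sX$ of finite type, $\sX^\diamond\subset\sX^\Diamond$ are the small and the big diamond, as in \cite{Zha}. They agree if $\sX$ is proper.
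\item We fix a prime $\ell\ne p$ and put $\Lambda=\F_\ell$. Our $\mu$ is inverse to the one in the body of \cite{Zha}. Neatness is meant in the sense of \cite{Pink}.
\end{itemize}

\section{Integral maps and normal v-sheaves}\label{sec:normal}

The idea of expressing normality by connectedness properties of the generic fiber comes from \cite{AGLR} and \cite{GL}. We need a form of it which applies to stacks.

\subsection{Integral maps}
\begin{defn}
A map of v-stacks is \emph{integral} if it is proper and each geometric fiber has the form $\ul P\times\Spa C$ for a profinite set $P$.
\end{defn}

\begin{lemma}\label{lem:integral}
An integral map $Z\to X$ is quasi-pro-\'etale. Hence integral maps are stable under composition, and integrality can be checked v-locally on the target.
\end{lemma}
\begin{proof}
We may assume that $X$ is strictly totally disconnected. Let $P$ be the profinite set dual to the Boolean algebra of open and closed subsheaves of $Z$. By properness, the restriction of $Z$ to a component $\Spa(C,C^+)$ of $X$ is $\ul{P'}\times\Spa(C,C^+)$ for a profinite set $P'$. Open and closed subsheaves commute with cofiltered limits of qcqs v-sheaves, so $P'$ is the corresponding fiber of $P\to\pi_0X$. Thus the proper map $Z\to X\times_{\ul{\pi_0X}}\ul P$ is bijective on geometric points, and is an isomorphism. For the last claim use \cite[Proposition 10.11]{Sch17}.
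\end{proof}

\begin{defn}
Let $U\subset X$ be an open substack. The pair $(X,U)$ has the \emph{extension property} if, for every integral map $Z\to X$, each section over $U$ extends uniquely to a section over $X$. A stack $X$ over $\Spd\Z_p$ has the extension property if $(X,X_\eta)$ does.
\end{defn}

Taking for $Z$ a closed substack, we see that $U$ is then dense. Taking $Z=X\sqcup X$, we see that finite decompositions of $U$ into open and closed pieces extend to $X$. The pieces again have the extension property.

\subsection{Normal pairs}
\begin{defn}
Let $X$ be a locally spatial diamond and $j:U\to X$ an open immersion. The pair $(X,U)$ is \emph{normal} if $\Lambda\to j_*\Lambda$ is an isomorphism of \'etale sheaves.
\end{defn}

\begin{lemma}\label{lem:normalext}
A normal pair has the extension property.
\end{lemma}
\begin{proof}
Let $f:Z\to X$ be integral. Uniqueness holds because $|U|$ is dense in $|X|$ and $f$ is separated. A section $s$ over $U$ gives a map of sheaves of rings $e:f_*\Lambda\to j_*\Lambda=\Lambda$. Let $\Gamma\subset|Z|$ be the closed locus where $f^*e$ agrees with the adjunction map $f^*f_*\Lambda\to\Lambda$.

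Pull back along any $\Spa(C,C^+)\to X$. Then $Z$ becomes $\ul P\times\Spa(C,C^+)$, and $f_*\Lambda$ becomes the constant sheaf $C^0(P,\Lambda)$. So $e$ becomes evaluation at a unique $z\in P$, and $\Gamma$ becomes $\{z\}\times\Spa(C,C^+)$. Hence $\Gamma$ is generalizing, and the closed subdiamond it defines maps isomorphically to $X$. Over $U$ it is the image of $s$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $(X,U)$ be normal, and let $U'$ be the preimage of $U$ under a map $X'\to X$. Then $(X',U')$ is normal in each of the following cases.
\begin{enumerate}[leftmargin=0.8cm]
\item The map is separated and $\ell$-cohomologically smooth.
\item We have $X'=\varprojlim X_n$, where each $X_n\to X$ is as in (1), the transition maps are qcqs, and each $X'\to X_n$ has nonempty connected geometric fibers.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is smooth base change \cite[Proposition 23.16]{Sch17}. For (2) we may assume that $X'$ and the $X_n$ are spatial. A qcqs \'etale $V\to X'$ comes from some $V_n\to X_n$ \cite[Proposition 11.23]{Sch17}. The qcqs map $\pi:V\to V_n$ satisfies $\pi_*\Lambda=\Lambda$. So $H^0(V,\Lambda)=H^0(V_n,\Lambda)$, and likewise over $U$. Now apply (1).
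\end{proof}

\begin{prop}\label{prop:scheme}
Let $\sX$ be a normal, flat, separated $\Z_p$-scheme of finite type. For every perfectoid space $T$ of characteristic $p$, the pair $(\sX^\Diamond\times T,\sX^\Diamond_\eta\times T)$ is normal. In particular, $\sX^\Diamond$ has the extension property.
\end{prop}
\begin{proof}
Suppose first that $\sX$ is strictly semistable over the integers of a finite extension $L/\Q_p$, with uniformizer $\pi$ and residue field $k_L$. The claim is \'etale local, so we may take
\[\sX=\Spec\CO_L[x_1,\dots,x_n]/(x_1\cdots x_r-\pi).\]
Adjoining compatible $p$-power roots of all $x_i$ gives an integral surjection $f:\widetilde X\to\sX^\Diamond\times T$, which is an isomorphism over the special fiber. By tilting, $\widetilde X$ is the open subspace of $(\mathbb A^n_{k_L})^\Diamond\times T$ where $x_1^\flat\cdots x_r^\flat$ is topologically nilpotent. Its generic fiber is the locus where this product is invertible.

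The zero section $i$ of an affine line over any base satisfies $i^!\Lambda=\Lambda(-1)[-2]$, so its complement defines a normal pair. Removing one coordinate hyperplane at a time, we see that $(\widetilde X,\widetilde X_\eta)$ is normal. Hence $\Lambda\subset j_*\Lambda\subset f_*\Lambda$. Along the special fiber the outer terms have the same stalks, which settles this case.

In general, \cite[Theorem 6.5]{dJ} gives a proper surjection $f':\sX'\to\sX$ and a proper map $\sX''\to\sX'\times_\sX\sX'$ which is surjective on generic fibers, where $\sX'$ and $\sX''$ are finite disjoint unions of strictly semistable schemes. Let $f'':\sX''\to\sX$ be the structure map. On the generic fiber, $\Lambda$ is the equalizer of $f'_*\Lambda\rightrightarrows f''_*\Lambda$. Applying $j_*$ and the first case, we get
\[j_*\Lambda=\mathrm{eq}(f'_*\Lambda\rightrightarrows f''_*\Lambda).\]
This holds on $\sX^\Diamond\times T$, and also on the scheme $\sX$. In both settings the stalks of the right side are computed from the connected components of the geometric fibers of $f'$ and $f''$. These components are unchanged by analytification. On the normal scheme $\sX$ we have $j_*\Lambda=\Lambda$, so the same holds on $\sX^\Diamond\times T$.

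The last assertion follows from Lemma \ref{lem:normalext} for $T=\Spa\F_p((t^{1/p^\infty}))$ and for $T\times T$, by descent.
\end{proof}

\subsection{Algebraization of coarse quotients}
\begin{defn}
A v-stack $\CF$ over $\Spd\Z_p$ is \emph{compact} if its structure map is quasi-compact with integral diagonal, and $\CF(R,R^+)=\CF(R,R^\circ)$ for all $(R,R^+)$. A map of v-stacks is \emph{quasi-integral} if each geometric fiber has the form $[\ul P/\ul\Gamma]$ after enlarging $C$, for a profinite group $\Gamma$ acting on a profinite set $P$.
\end{defn}

An integral map followed by a quasi-integral map is quasi-integral, by Lemma \ref{lem:integral}.

\begin{lemma}\label{lem:coarse}
Let $f:\CF\to\CF'$ be a map of compact stacks.
\begin{enumerate}[leftmargin=0.8cm]
\item The sheaf $\CF^c$ is proper over $\Spd\Z_p$. If $\CF$ has the extension property, so does $\CF^c$.
\item The map $f$ is proper over any open substack over which it is $0$-truncated.
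\item If $f$ is quasi-integral, then $\CF^c\to\CF'^c$ is integral.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Base change to an affinoid perfectoid $S$, and choose an affinoid perfectoid $T$ surjecting onto $\CF_S$. Replacing $T$ by its canonical compactification, we may assume that it is proper over $S$. Then $\CF^c_S$ is the quotient of $T$ by the image of the proper map $T\times_{\CF_S}T\to T\times_ST$. This is a closed equivalence relation, so the quotient is proper. The second claim holds because maps from $\CF$ to a sheaf factor uniquely through $\CF^c$.

(2) By cancellation, $f$ is qcqs with proper diagonal and satisfies the valuative criterion. Where $f$ is $0$-truncated, its diagonal is a proper injection, hence a closed immersion.

(3) The map is proper by (1). Let $z'$ be a geometric point of $\CF'$ with fiber $[\ul P/\ul\Gamma]$. The fiber of $\CF^c$ over the class of $z'$ is the quotient of the profinite set $P/\Gamma$ by the profinite group $\Aut(z')$. This is again profinite.
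\end{proof}

We say that a compact stack $\CF$ is \emph{modeled} by $\sX$ if $\sX$ is a normal, flat, projective $\Z_p$-scheme and $\CF^c\cong\sX^\Diamond$. The functor $\sX\mapsto\sX^\Diamond$ is fully faithful on such schemes, by \cite[Proposition 18.4.1]{SW} and formal GAGA. So $\sX$ is unique and functorial.

\begin{prop}\label{prop:alg}
Let $\CF\to\CF'$ be a quasi-integral map of compact stacks which have the extension property. Assume that $\CF^c_\eta\to\CF'^c_\eta$ comes from a finite map $X\to X'$ of normal projective $\Q_p$-schemes.
\begin{enumerate}[leftmargin=0.8cm]
\item If $\CF'$ is modeled by $\sX'$, then $\CF$ is modeled by the normalization of $\sX'$ in $X$.
\item If $\CF$ has a model and $X\to X'$ is surjective, then $\CF'$ has a model.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The normalization $\sX$ is finite over $\sX'$. So $\sX^\Diamond$ and $\CF^c$ are both integral over $\sX'^\Diamond$, and both have the extension property. The identification of their generic fibers therefore extends to maps in both directions. These are mutually inverse by uniqueness.

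(2) By the extension property we may assume that $X'$ is connected. Choose a component of the model of $\CF$ which dominates $X'$. Let $\sY$ be its normalization in a finite field extension which is Galois over the function field of $X'$, with group $\Delta$. Then $\sY^\Diamond\to\CF'^c$ is integral. By Proposition \ref{prop:scheme}, the action of $\Delta$ on the generic fiber extends to an action on $\sY^\Diamond$ over $\CF'^c$. By full faithfulness, $\Delta$ acts on $\sY$.

The quotient $\sX'=\sY/\Delta$ is normal, flat and projective. The maps $\sY\to\sX'$ and $\Delta\times\sY\to\sY\times_{\sX'}\sY$ are finite and surjective, so $\sX'^\Diamond=\sY^\Diamond/\Delta$. We obtain an integral map $\sX'^\Diamond\to\CF'^c$ which is an isomorphism on generic fibers. As in (1), it is an isomorphism.
\end{proof}

\section{Moduli of \texorpdfstring{$\G$}{G}-shtukas}\label{sec:sht}

In this section $G$ is any connected reductive group over $\Q_p$, with a parahoric model $\G$ and a minuscule conjugacy class $\mu$ defined over $E$. Let $\M\subset\Gr_{\G,\CO_E}$ be the local model. It is stable under the positive loop group. It is the diamond of a normal, flat, projective $\CO_E$-scheme, by \cite[Theorem 1.2]{AGLR} and \cite[Corollary 1.4]{GL}.

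\subsection{Shtukas over products of points}
Let $\xi\in W(R^+)$ define an untilt of $\Spa(R,R^+)$ over $\CO_E$, and let $A$ be $W(R^+)$ or $W(R^\circ)$. An element $b\in\G(A[1/\xi])$ defines a shtuka $\CP_b$, namely the trivial torsor with Frobenius $b\varphi$. It is bounded by $\mu$ if and only if the point $\pos(b)=b^{-1}\G(\Bdr^+)$ of $\Gr_\G$ lies in $\M$. Since $A[1/\xi]\cap\Bdr^+=A$, we have
\begin{equation}\label{eq:pos}
\pos(b)=\pos(b')\iff b'b^{-1}\in\G(A).
\end{equation}
We fix a closed immersion $\G\subset\mathrm{SL}_n$, and an integer $m$ such that the matrices $\xi^mb^{\pm1}$ have entries in $A$ whenever $\pos(b)\in\M$. Recall that shtukas do not depend on $R^+$.

\begin{lemma}\label{lem:bkf}
Let $S$ be a product of points with an untilt over $\CO_E$, and let $A=W(R^\circ)$.
\begin{enumerate}[leftmargin=0.8cm]
\item Every $\G$-shtuka on $S$ is isomorphic to some $\CP_b$. The isomorphisms $\CP_b\to\CP_{b'}$ are the elements $g\in\G(A)$ with $gb=b'\varphi(g)$.
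\item Every $S$-point of $\M$ has the form $\pos(b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A=\prod_iA_i$ with $A_i=W(\CO_{C_i})$. By Ansch\"utz \cite{Ans}, every $\G$-torsor on the punctured spectrum of $A_i$ is trivial.

(1) Vector bundle shtukas on $S$ are tensor equivalent to Breuil--Kisin--Fargues modules over $A$. This is \cite[Proposition 11.10]{Zha}, based on work of Gleason--Ivanov--Zillinger. So a $\G$-shtuka gives a tensor functor from representations of $\G$ to finite projective $A$-modules. This functor is the product of its base changes to the $A_i$, and each of these is trivial by Ansch\"utz's theorem. Both claims follow.

(2) By Beauville--Laszlo gluing, the restriction of the point to $\Spa C_i$ gives a torsor on the punctured spectrum of $A_i$, trivialized away from $\xi$. This torsor is trivial, so the restriction is $\pos(b_i)$ for some $b_i$. The $b_i$ have poles of order at most $m$, so $b=(b_i)$ lies in $\G(A[1/\xi])$. By density, $\pos(b)$ is the given point.
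\end{proof}

We will use the following consequence of the Dieudonn\'e--Manin classification. If $N$ is an isocrystal over $C$, then the sheaf $R\mapsto(N\otimes_{W(C)}W(R))^{\varphi=1}$ over $\Spa C$ is $\ul{N^{\varphi=1}}$. Note that $\xi$ is invertible in $W(C)[1/p]$, so that a shtuka over $\Spa C$ gives an isocrystal over $C$ for any untilt.

\begin{prop}[{Cf.\ \cite[Theorem 11.19]{Zha}}]\label{prop:compact}
The stack $\Sht_{\G,\mu}$ is compact.
\end{prop}
\begin{proof}
Consider $\CP_b$ and $\CP_{b'}$ over a product of points. By Lemma \ref{lem:bkf}, their sheaf of isomorphisms is
\[(R',R'^+)\mapsto\{g\in\G(W(R'^\circ))\mid gb=b'\varphi(g)\}.\]
It is closed in a product of compactified unit discs, hence proper. Over $\Spa C$ it is a proper subsheaf of $\ul V$ for a finite-dimensional $\Q_p$-vector space $V$, hence profinite. So the diagonal is integral.

Let $S$ be an affinoid perfectoid over $\Spd\Z_p$. Represent all geometric points of $\Sht_{\G,\mu}\times_{\Spd\Z_p}S$ by elements $b_i$. Then $(b_i)$ defines a map to this stack from a product of points, which we may take to be proper over $S$. This map is proper and hits all geometric points, so it is surjective.
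\end{proof}

\subsection{The extension theorem}
\begin{theorem}\label{thm:ext}
For every v-stack $I$ over $\Bun_G$, the stack $X=I\times_{\Bun_G}\Sht_{\G,\mu}$ has the extension property.
\end{theorem}

\begin{proof}
Let $T=\Spa(R,R^\circ)$ be a product of points and $\sigma:T\to X$ a map. We will factor $\sigma$ as
\[T\xrightarrow{o}D\xrightarrow{u}X,\]
where $(D,u^{-1}X_\eta)$ is a normal pair. Write the shtuka of $\sigma$ as $\CP_b$, with leg $\xi_0$. Choose a pseudo-uniformizer $\varpi\in R$ with $\xi_0\in(p,[\varpi^3])$.

\emph{Step 1: a neighborhood in the local model.} A geometric point of $\M\times T$ determines a second untilt $\xi$, and an element $h\in\G(W(\CO_C)[1/\xi])$ up to left multiplication by $\G(W(\CO_C))$. Let $V\subset\M\times T$ be the subfunctor defined by requiring that at each geometric point
\begin{equation}\label{eq:nbhd}
\xi\in(p,[a\varpi^2]),\qquad(\xi^mh)(\xi_0^mb^{-1})\equiv0\bmod(p^{2m},[a\varpi^2])
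\end{equation}
for some $a\in C$ with $|a|<1$. Over a product of points we can choose $h$ globally. The conditions then say that finitely many Teichm\"uller coordinates, divided by $\varpi^2$, are topologically nilpotent. Hence $V$ is open. It contains the section $\pos(b)$, and $(V,V_\eta)$ is normal by Proposition \ref{prop:scheme}.

\emph{Step 2: the space $D$.} For a map $S'=\Spa(R',R'^+)\to V$, both $\xi$ and $\xi_0$ are unit multiples of $p$ in $W(R'^+)/[\varpi]$. This ring has no $p$-torsion. Let $D\to V$ be the sheaf of those $h\in\G(W(R'^+)[1/\xi])$ for which $\pos(h)$ is the given point of $\M$ and
\[h=b\quad\text{in }\G\big((W(R'^+)/[\varpi])[1/p]\big).\]
Taking $h=b$ defines $o:T\to D$. By \eqref{eq:pos}, $D$ is a pseudo-torsor under
\[\CK:(R',R'^+)\mapsto\ker\big(\G(W(R'^+))\to\G(W(R'^+)/[\varpi])\big).\]

We check that it is a torsor. Let $S'$ be a product of points, put $A'=W(R'^\circ)$, and choose a representative $h\in\G(A'[1/\xi])$. By \eqref{eq:nbhd}, the image of $hb^{-1}$ in $\G((A'/[\varpi^2])[1/p])$ has integral entries, so it lies in $\G(A'/[\varpi^2])$. As $\G$ is smooth, it lifts to $k\in\G(A')$. Replace $h$ by $k^{-1}h$, and scale $\xi$ and $\xi_0$ to be congruent to $p$. Then $\xi^mh\equiv\xi_0^mb$ modulo $[\varpi^2]A'$. This ideal is contained in $[\varpi]W(R'^+)$, so $h\in D(S')$.

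Truncating Witt vectors, we write $\CK=\varprojlim\CK_r$. Each $\CK_r$ is an open subgroup of the diamond of a smooth algebraic group over $T$. In coordinates at the identity of $\G$, the group $\CK$ is a product of closed discs, and $\CK\to\CK_r$ is the projection to finitely many of them. Hence $D$ is the limit of its pushouts to the $\CK_r$, and this tower is as in Lemma \ref{lem:smooth}(2). So $(D,D_\eta)$ is normal.

\emph{Step 3: the map $u$.} Let $h\in D(R',R'^+)$, and let $B$ be the $p$-adic completion of $W(R'^+)[[\varpi]/p^2]$. Frobenius acts on $B$, and $\xi,\xi_0\in pB^\times$. Define $\lambda_r\in\G(B[1/p])$ by
\[\lambda_0=1,\qquad\lambda_{r+1}=h\,\varphi(\lambda_r)\,b^{-1}.\]
The entries of $hb^{-1}-1$ lie in $p^{-2m}[\varpi]B$. By induction, the entries of $\lambda_{r+1}-\lambda_r$ lie in
\[p^{-2m(r+1)}[\varpi]^{p^r}B\subset p^{2p^r-2m(r+1)}B.\]
So the $\lambda_r$ converge to some $\lambda\in\G(B[1/p])$, and $\lambda b=h\varphi(\lambda)$. Thus $\lambda$ identifies $\CP_b$ with $\CP_h$ on the region $0<|[\varpi]|\le|p|^2$. It therefore identifies their $G$-bundles on the Fargues--Fontaine curve. We let $u(h)$ consist of the point of $I$ given by $\sigma$, the shtuka $\CP_h$, and this identification. Then $u^{-1}X_\eta=D_\eta$. For $h=b$ we have $\lambda=1$, so $u\circ o=\sigma$.

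\emph{Step 4: conclusion.} Let $Z\to X$ be integral, with a section $s$ over $X_\eta$. By Lemma \ref{lem:normalext}, $u^*s$ extends uniquely over $D$. Restricting along $o$ gives a lift $s(\sigma):T\to Z$ of $\sigma$.

This lift does not depend on the choices. If $b$ is replaced by $gb\varphi(g)^{-1}$, then $h\mapsto gh\varphi(g)^{-1}$ identifies the two spaces $D$ and conjugates $\lambda$ by $g$. If $\varpi$ is replaced by a divisor, then the old $D$ is contained in the new one, and $\lambda$ is unchanged. Both maps commute with $o$ and $u$, so the claim follows from uniqueness over $D$. For the same reason, $s(\sigma)$ is compatible with pullback in $T$ and with isomorphisms of $\sigma$.

Since $Z\to X$ is proper, we get compatible lifts on all products of points $\Spa(R,R^+)$ over $X$. They define a section which extends $s$. Any other extension has the same pullback to each $D$, so it is equal to this one.
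\end{proof}

\subsection{Change of group}
\begin{prop}\label{prop:change}
Let $(\G,\mu)\to(\G',\mu')$ be a morphism of data as above.
\begin{enumerate}[leftmargin=0.8cm]
\item If $G\to G'$ is a closed immersion and $\G(\breve\Z_p)$ has finite index in $G(\breve\Q_p)\cap\G'(\breve\Z_p)$, then $\Sht_{\G,\mu}\to\Sht_{\G',\mu'}$ is integral.
\item If $G'=G^\ad$ and $\G'$ is the parahoric of the same facet, then this map is quasi-integral.
\end{enumerate}
\end{prop}
\begin{proof}
The map $\Spd\CO_E\to\Spd\CO_{E'}$ has finite fibers, so we may base change the target to $\CO_E$.

(1) The map is $0$-truncated by Lemma \ref{lem:bkf}, hence proper by Lemma \ref{lem:coarse}. Let $\Psi$ be its fiber over a geometric point $\CP_{b'}$. A point of $\Psi$ over a product of points is given by $g\in\G'(A)$ with $gb=b'\varphi(g)$, up to right multiplication by $\G(A)$. Here $b$ is determined by $g$.

Since $G$ is reductive, it is the stabilizer of a vector $v$ in a representation of $G'$. Let $N$ be the isocrystal over $C$ attached to this representation and to $b'$. Then $g\mapsto gv$ defines a map $\Psi\to\ul{N^{\varphi=1}}$, which lands in a compact subset. By Lemma \ref{lem:integral} it suffices to show that its fibers are finite. As they are proper, it is enough to bound their number of $C'$-points independently of $C'$.

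Let $A=W(\CO_{C'})$. If $g_1v=g_2v$, then $g_1^{-1}g_2\in G(A[1/p])\cap\G'(A)$. Moreover $\G(A)=G(A[1/p])\cap\G(W(C'))$. So the number of points is at most the cardinality of
\[\big(G(W(C')[1/p])\cap\G'(W(C'))\big)/\G(W(C')).\]
This is the set of $C'$-points of the fiber over the origin of the map of Witt vector affine Grassmannians. That fiber is ind-perfectly of finite type over $\overline\F_p$, and it has finitely many $\overline\F_p$-points by assumption. Hence it is finite.

(2) Embed $Z_G$ in an induced torus $T_0$, and put $\widetilde G=(G\times T_0)/Z_G$. Let $\widetilde\G$ be its parahoric for the given facet. Part (1) applies to $\G\to\widetilde\G$, so we may assume that $Z_G=T_0$. Then $\G\to\G'$ is smooth and surjective, and its kernel is the connected N\'eron model $\CT_0$. Indeed, on open cells this reduces to the same statement for connected N\'eron models of tori, which holds because $T_0$ is induced.

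It follows that two geometric points of a fiber can be written as $\CP_b$ and $\CP_{tb}$, with $t\in\CT_0(A[1/\xi])$. Both are bounded by $\mu$, so the valuation of $t$ dies in the maximal torus quotient $G^{\mathrm{ab}}$. This valuation lies in $X_*(T_0)$ or in its inertia coinvariants. Both groups are torsion free and $T_0\to G^{\mathrm{ab}}$ is an isogeny, so $t\in\CT_0(A)$. By Lang's theorem $t=c\varphi(c)^{-1}$ for some $c\in\CT_0(A)$. Thus the two points are isomorphic, and a nonempty fiber is the classifying stack of $\CT_0(\Z_p)$.
\end{proof}

\section{Minimal compactification}\label{sec:min}

From now on all Shimura data are of abelian type. We write $\CS\subset\CS^*$ for the limits of the diamonds of $\Sh_K\subset\Sh_K^*$ over all levels. In this section $K^p$ need not be neat.

\subsection{Recollections}
\begin{theorem}[{\cite[Theorem I]{DHKZ2}, \cite[Theorems A, B]{Kim}}]\label{thm:igs}
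There is a v-stack $\Igs$ over $\Bun_{G,\mu^{-1}}$ with an action of $\ul{G(\Af^p)}$, and a $G(\Af)$-equivariant isomorphism $\Igs\times_{\Bun_G}\Gr\cong\CS$ over $\Gr$ under which the Frobenius of $\Igs$ acts trivially. It is unique, and functorial in the Shimura datum. The sheaves $\CS^\circ_{K^p}\subset\CS_{K^p}$ descend accordingly to $\Igs^\circ_{K^p}\subset\Igs_{K^p}$.
\end{theorem}

Following Kim, we record the descent datum on $\CS$ by the uniformization map
\[\Theta:\CR=\CS\times_{\Bun_G}\Gr\longrightarrow\Igs\times_{\Bun_G}\Gr=\CS.\]
It is equivariant for $G(\Af^p)$ and for the action of $G(\Q_p)$ on the factor $\Gr$. It is invariant for the action of $G(\Q_p)$ on the first factor.

We also use the following known facts.
\begin{itemize}[leftmargin=0.7cm]
\item The map $\pi_{HT}$ extends to $\CS^*$ \cite{HJ}. The extension is unique, hence defined over $E$.
\item Morphisms of Shimura data induce maps of minimal compactifications \cite{Pink}. If the kernel is central, these maps are finite at finite level, and the preimage of the boundary is the boundary. At infinite level they are then integral.
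\item The map $[\Gr/\ul{K_p}]\to\Bun_G$ is separated, representable in locally spatial diamonds and $\ell$-cohomologically smooth \cite[Theorem IV.1.19]{FS}.
\end{itemize}

\subsection{Extending the uniformization map}
\begin{lemma}\label{lem:Snormal}
The pair $(\CS^*,\CS)$ is normal.
\end{lemma}
\begin{proof}
A quasi-compact separated \'etale $V\to\CS^*$ comes from a rigid space $V_K$, \'etale over $\Sh_K^*$, for some neat $K$. We may assume that $V_K$ is connected. For $K'$ open and normal in $K$, let $V_{K'}$ be its pullback to level $K'$. Let $U_{K'}\subset V_{K'}$ and $U\subset V$ be the complements of the boundary.

Each $V_{K'}$ is normal, so $H^0(V_{K'},\Lambda)=H^0(U_{K'},\Lambda)$ by the Riemann extension theorem \cite{Lut}. The colimit of the left sides is $H^0(V,\Lambda)$. On the connected space $U_K$, the direct image of $\Lambda$ from $U$ is the increasing union of the local systems given by the covers $U_{K'}$. A global section which lies in one of them at one point does so everywhere. Hence the colimit of the right sides is $H^0(U,\Lambda)$.
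\end{proof}

\begin{prop}\label{prop:theta}
The map $\Theta$ extends uniquely to a map over $\Gr$
\[\Theta^*:\CR^*=\CS^*\times_{\Bun_G}\Gr\to\CS^*.\]
\end{prop}
\begin{proof}
Let $K_p$ act through the factor $\Gr$. By Lemmas \ref{lem:Snormal} and \ref{lem:smooth}, the pair $(\CR^*/K_p,\CR/K_p)$ is normal. In particular $\CR$ is dense in $\CR^*$, which gives uniqueness.

For existence it suffices to find a closed subsheaf $\Gamma\subset\CR^*\times_\Gr\CS^*$ which is integral over $\CR^*$ and contains the graph of $\Theta$. Indeed, after intersecting its translates we may assume that $\Gamma$ is $K_p$-stable. Then Lemma \ref{lem:normalext} applies to $\Gamma/K_p\to\CR^*/K_p$.

\emph{The Siegel case.} Let $G=\mathrm{GSp}_{2g}$ with $g\ge2$. By \cite[Theorem 9.40]{Zha}, the descent datum on the good reduction locus extends to $\CS^*$. By \cite{CHZ} it preserves $\CS$. In Zhang's construction, $\CS^*$ is the compactified affinization of the good reduction locus relative to $\Gr$. So the Hecke and Frobenius conditions of Theorem \ref{thm:igs} are inherited from that locus. By the uniqueness in that theorem, the induced descent datum on $\CS$ is $\Theta$.

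\emph{Going up.} Let $f:(G,X)\to(G',X')$ have central kernel, and assume that $\Theta'^*$ exists. Since $\CS^*\to\CS'^*$ is integral, we can take
\[\Gamma=\{(r,s)\mid f(s)=\Theta'^*(f(r))\}.\]
This settles the Hodge type case and reduces the general case to the adjoint one.

\emph{The adjoint case.} Let $G$ be adjoint, and choose $f:(G_1,X_1)\to(G,X)$ with $G_1$ of Hodge type and $G_1^\ad=G$. Its Schubert cell is $\Gr_1=\Gr\times_{\Spd E}\Spd E_1$. Put $\CR'=\CS_1^*\times_{\Bun_G}\Gr_1$.

Modifications of type $\mu_1$ of a bundle in $\Bun_{G_1,\mu_1^{-1}}$ correspond bijectively to those of its adjoint bundle. The modified bundle has trivial Kottwitz invariant. So it is trivial exactly when it is semistable, and this can be tested on the adjoint bundle. Thus $\CR_1^*$ and $\CR'$ are torsors over the same base, under $G_1(\Q_p)$ and $G(\Q_p)$ respectively. It follows that $f\circ\Theta_1^*$ extends to a $G(\Q_p)$-equivariant map $\Theta':\CR'\to\CS^*$.

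Choose a compact open subset $\Sigma\subset G(\Af)$ such that $\ul\Sigma\times\CS_1^*\to\CS^*$ is surjective. Then $\ul\Sigma\times\CR'\to\CR^*$ is an integral surjection. On its source, $(\gamma,r)\mapsto\gamma^p\Theta'(r)$ extends the pullback of $\Theta$, where $\gamma^p$ is the component of $\gamma$ away from $p$. Let $\Gamma$ be the image of $\ul\Sigma\times\CR'$ in $\CR^*\times_\Gr\CS^*$. It is closed and contains the graph of $\Theta$. Its geometric fibers are given by compact subsets of the totally disconnected Hausdorff space $\varprojlim_K\Sh_K^*(C^\sharp)$, so they are profinite.
\end{proof}

\begin{cor}\label{cor:igsstar}
Theorem \ref{main}(1) holds. The stacks $\Igs^*_{K^p}$ are Hecke equivariant and functorial. For a morphism of Shimura data with central kernel, the map
\[\Igs^*_{K^p}\to\Igs'^*_{K'^p}\times_{\Bun_{G'}}\Bun_{G,\mu^{-1}}\]
is integral.
\end{cor}
\begin{proof}
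The map $\Gr\to\Bun_G$ is universally open, so $\CS$ stays dense in $\CS^*$ after repeated base change along it. Hence $\Theta^*$ inherits from $\Theta$ the cocycle condition, the equivariance and the functoriality. It therefore defines a descent datum on $\CS^*_{K^p}=\CS^*/\ul{K^p}$ along the v-cover $\Gr\to\Bun_{G,\mu^{-1}}$. The remaining assertions can be checked after pullback to $\Gr$, where they are clear.
\end{proof}

\subsection{The fiber products}
The stack $\CF_K^*$ is proper over $\Sht_{\G,\mu}$, so it is compact. The coarse quotient of its generic fiber $[\CS^*_{K^p}/\ul{K_p}]$ is $\Sh_K^{*,\Diamond}$. By Theorem \ref{thm:ext}, both $\CF_K^*$ and $\CF_K$ have the extension property.

\begin{lemma}\label{lem:boundary}
Suppose that $\CF_K^*$ is modeled by $\sX_K^*$. Let $\sX_K$ be the complement of the Zariski closure $\partial\sX$ of the boundary of $\Sh_K^*$. Then $\CF_K$ is the preimage of $\sX_K^\Diamond$.
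\end{lemma}
\begin{proof}
The boundary of $\CS^*_{K^p}$ descends to a closed substack of $\Igs^*_{K^p}$. Its pullback $\partial\CF\subset\CF_K^*$ has dense generic fiber, by Theorem \ref{thm:ext}. The generic fiber of $(\partial\sX)^\Diamond$ is also dense, by Proposition \ref{prop:scheme} applied to the normalization. So $(\partial\CF)^c$ and $(\partial\sX)^\Diamond$ are closed subsheaves of $\sX_K^{*,\Diamond}$ with the same dense generic fiber. Hence they are equal.
\end{proof}

\section{The Siegel case}\label{sec:siegel}

Let $\G=\mathrm{GSp}_{2g}$ with $g\ge2$, and let $K^p$ be a principal congruence subgroup of level at least $3$. Let $\CA\subset\CA^*$ be the Siegel moduli scheme over $\Z_p$ and its minimal compactification. We drop $K$, $\G$ and $\mu$ from the notation. Isomorphisms of polarized $p$-divisible groups are allowed to scale the polarization by $\Z_p^\times$.

\begin{theorem}\label{thm:siegel}
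The stack $\CF^*$ is modeled by $\CA^*$. The preimages of $\CA^\diamond$ and $\CA^\Diamond$ are $\CF^\circ$ and $\CF$, and $\CF$ is a sheaf.
\end{theorem}

We start from the following results.
\begin{enumerate}[label=(S\arabic*),leftmargin=1.1cm]
\item We have $\CF^\circ=\CA^\diamond$, and the map to $\Sht$ is given by the universal $p$-divisible group \cite[Theorem 11.23]{Zha}, \cite[Theorem VII]{DHKZ1}.
\item Let $T\to\Sht$ be strictly totally disconnected. Then $\CF_T^\circ$ is a qcqs perfectoid space, and $\CF_T^*$ is the canonical compactification over $T$ of the affinoid perfectoid space with ring $\CO(\CF_T^\circ)$. The map $\CO^+(\CF_T^\circ)/\varpi\to(\CO^+/\varpi)(\CF_T^\circ)$ is an almost isomorphism \cite[9.37--9.39]{Zha}.
\item Let $\BX$ be a principally polarized $p$-divisible group of height $2g$ over an algebraically closed field $k$ of characteristic $p$. Let $\sC\subset\CA_k$ be its central leaf and $\Ig$ its perfect Igusa variety. The partial minimal compactification $\sC^*\subset\CA_k^*$ consists of the abelian varieties $B$ with
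\[B[p^\infty]\times(\mu_{p^\infty}\times\Q_p/\Z_p)^{g-\dim B}\cong\BX.\]
It is affine, and its normalization $\Ig^*$ in $\Ig$ equals $\Spec\CO(\Ig)$ \cite[9.19, 9.20, 9.24]{Zha}. The reduced preimage $\sC^\tor$ of $\sC^*$ in a smooth toroidal compactification is smooth, and $\sC$ is open and dense in it \cite[2.3.2, 2.3.13, 3.4.2]{LS}.
\end{enumerate}

\subsection{The \texorpdfstring{$p$}{p}-divisible group at the boundary}
Fix a smooth projective toroidal compactification $\CA^\tor$ whose boundary is a relative simple normal crossings divisor \cite{FC}. It carries a semi-abelian scheme $A$, and $\CA^\tor\to\CA^*$ has geometrically connected fibers. Let $\CA_n$ be the stack of $p^n$-th roots of the boundary components, and put $\CA_\infty=\varprojlim\CA_n$. On perfect $\F_p$-algebras, $\CA_\infty$ and $\CA^\tor$ have the same points.

The next lemma is a form of the theory of log $p$-divisible groups, cf.\ \cite{Ino}, \cite{WZ}. We prove the version we need.

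\begin{lemma}\label{lem:H}
The principally polarized $p$-divisible group on $\CA$ extends to one on $\CA_\infty$, denoted $\CH$. In characteristic $p$ it has the following properties.
\begin{enumerate}[leftmargin=0.8cm]
\item We have $\Lie\CH=\Lie A$.
\item For $y\in\CA^\tor(\CO_C)$, let $B$ be the abelian part of the Raynaud extension of $A_y$. Then $\CH_y\cong B[p^\infty]\times(\mu_{p^\infty}\times\Q_p/\Z_p)^{g-\dim B}$. Its isomorphism class depends only on the image of $y$ in $\CA^*(\CO_C)$.
\item Along a nilpotent thickening of $\F_p$-algebras, lifts of a point $y$ of $\CA_\infty$ correspond bijectively to lifts of $\CH_y$ with its polarization.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a finite flat group scheme of $p$-power order on a normal noetherian flat $\Z_p$-scheme. It can be recovered functorially from its restriction to the complement of a $\Z_p$-flat divisor: normalize after inverting $p$, and then push forward across a subset of codimension two. This recipe commutes with smooth base change and with completion of excellent rings. So it suffices to extend $A[p^n]$ over $R[q_1^{1/p^n},\dots,q_r^{1/p^n}]$. Here $R$ is a completed strict local ring of $\CA^\tor$ of residue characteristic $p$, and the $q_i$ define the boundary components. The extensions then descend to $\CA_n$, and the transition maps and polarizations extend as well.

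Let $0\to T\to\widetilde B\to B\to0$ be the Raynaud extension over $R$, and put $q=q_1\cdots q_r$. By \cite[III.7]{FC}, over $R[1/q]$ the group $A[p^n]$ is the $p^n$-torsion of a $1$-motive $\iota:M\to\widetilde B(R[1/q])$, namely
\[\{(x,e)\in M\times\widetilde B\mid e^{p^n}=\iota(x)\}/\{(p^nx,\iota(x))\}.\]
The composite $M\to B$ is defined over $R$, and $R[1/q]^\times=R^\times\times\prod q_i^\Z$. So we can write $\iota=\iota_0\iota_1$, where $\iota_0:M\to\widetilde B(R)$, and $\iota_1:M\to T(R[1/q])$ is given by monomials in the $q_i$. Dividing $e$ by the monomial root $\iota_1(x)^{1/p^n}$ identifies $A[p^n]$ with the $p^n$-torsion of the $1$-motive $\iota_0$. The latter is finite flat over $R$. This constructs $\CH$.

Locally $\CH$ has the self-dual filtration $T[p^\infty]\subset\widetilde B[p^\infty]\subset\CH$, with \'etale top quotient $M\otimes\Q_p/\Z_p$. This gives (1).

For (2), note that $\CH_y\to M\otimes\Q_p/\Z_p$ has a section, as finite flat covers of $\CO_C$ split. The section is isotropic, because $\Hom(\Q_p/\Z_p,\mu_{p^\infty})=0$ over a reduced $\F_p$-algebra. Its sum with $T[p^\infty]$ is then nondegenerate, with orthogonal complement $B[p^\infty]$. The polarized abelian scheme $B$ is defined on the formal completion of $\CA^\tor$ along a fiber of $\CA^\tor\to\CA^*$. By the theorem on formal functions it is pulled back from the completed strict local ring of $\CA^*$, see \cite[Proposition 7.2.3.16]{Lan}. This proves (2).

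For (3), consider a thickening with square zero ideal $J$. The boundary defines a smooth map from $\CA^\tor_{\F_p}$ to a power $\mathcal L$ of $[\mathbb A^1/\mathbb G_m]$. Its relative tangent bundle is the logarithmic tangent bundle $\CT$. The stack $\CA_{\infty,\F_p}$ is the pullback of $\varprojlim_{\mathrm{Frob}}\mathcal L$, whose points lift uniquely. So the lifts of $y$ form a torsor under $\CT\otimes J$.

By Grothendieck--Messing theory, the polarized lifts of $\CH_y$ form a torsor under $\CT'\otimes J$, where $\CT'$ is the dual of $\mathrm{Sym}^2(\Lie A)^\vee$. The map of torsors is equivariant for the tangent map $\CT\to\CT'$, which is a map of vector bundles on $\CA_{\infty,\F_p}$. On the schematically dense open $\CA_{\F_p}$ it is the Kodaira--Spencer map. So it is the logarithmic Kodaira--Spencer map everywhere, and this is an isomorphism by \cite[Theorem IV.5.7]{FC}.
\end{proof}

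\subsection{Fibers in characteristic \texorpdfstring{$p$}{p}}
Put $Y=(\CA^\tor_{\F_p})^\Diamond$. The group $\CH$ defines a map $Y\to\Sht$ which extends the one on $\CA^\diamond_{\F_p}$. For a geometric point $x$ of $\Sht$ in characteristic $p$, the fiber $Y_x$ is proper over $\Spa C$ and contains $\CF_x^\circ$.

\begin{prop}\label{prop:fiber}
Restriction gives an isomorphism $\CO(Y_x)\cong\CO(\CF_x^\circ)$. The resulting $\Aut(x)$-equivariant map $\nu:Y_x\to\CF_x^*$ is surjective.
\end{prop}
\begin{proof}
Embed the residue field $k$ in $\CO_C$. By \cite[Corollary 25.1.3]{SW}, $x$ comes from an $\CO_C$-point of a Rapoport--Zink space, with $p$-divisible group $H$. This space is locally formally of finite type. So modulo some pseudo-uniformizer $\varpi$, the polarized group $H$ is the base change of a group $\BX$ over $k$.

For an $\CO_C$-algebra $R$, let $I_H(R)$ classify the points $y\in\CA_\infty(R)$ together with an isomorphism $\CH_y\cong H_R$. Define $I_\BX$ in the same way. By (S3) and Lemma \ref{lem:H}(2), $\sC^\tor$ is the locus where $\CH$ is geometrically isomorphic to $\BX$. Hence on perfect algebras $I_\BX$ is represented by an $\Aut(\BX)$-torsor $\Ig^\tor$ over the perfection of $\sC^\tor$ \cite[Section 2.2]{CS}. If $R$ is perfect and $\varpi$-adically complete, Lemma \ref{lem:H}(3) gives
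\[I_H(R)=I_H(R/\varpi)=I_\BX(R/\varpi)=I_\BX(R)=\Ig^\tor(R).\]
We obtain a map to $Y_x$ from the generic fiber $\Ig_C^\tor$ of $\Ig^\tor\times_k\Spf\CO_C$.

Over a geometric point, isomorphisms of shtukas and of $p$-divisible groups are the same, by Lemma \ref{lem:bkf} and \cite[Theorem 17.5.2]{SW}. So $\Ig_C^\tor\to Y_x$ and its restriction $\Ig_C\to\CF_x^\circ$ are bijective on geometric points. They therefore become isomorphisms on canonical compactifications. A \v Cech computation now gives
\[\CO(Y_x)=\CO(\Ig^\tor)\widehat\otimes_kC,\qquad\CO(\CF_x^\circ)=\CO(\Ig)\widehat\otimes_kC.\]
The scheme $\Ig^\tor$ is normal and contains $\Ig$ as a dense open. Hence
\[\CO(\Ig^*)\subset\CO(\Ig^\tor)\subset\CO(\Ig)=\CO(\Ig^*).\]
This proves the first claim, and by (S2) it defines $\nu$.

On geometric points, $\nu$ is the map $\Ig^\tor(\CO_{C'})\to\Ig^*(\CO_{C'})$. The morphism $\Ig^\tor\to\Ig^*$ is dominant. It is universally closed, because $\Ig^\tor\to\sC^*$ is. So it is surjective, and $\nu$ is surjective by the valuative criterion.
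\end{proof}

\begin{lemma}\label{lem:constant}
Let $P$ be a projective scheme over $C$, and let $\widetilde P\to P^\Diamond$ be a torsor under a profinite group, where the diamond is taken over $\Spa C$. Then every function on $\widetilde P$ is constant on each connected component.
\end{lemma}
\begin{proof}
We may assume that $P$ is reduced. A component is a limit of connected finite \'etale covers $P_n$ of a component of $P$. Suppose that $f$ is a nonzero function on it which vanishes at some $C$-point. Locally, $f$ is a uniform limit of $p$-power roots of analytic functions on the $P_n$. Replace $f$ by a scalar multiple of a suitable $f^{p^j}$. We then find a finite affinoid cover of some $P_n$, and functions $f_i$ on its members, with $\|f-f_i\|<1=\|f\|$.

For a suitable formal model of $P_n$, the reductions of the $f_i$ glue to a function on the reduced special fiber. This fiber is proper and connected, and the function vanishes at a point. So it is zero, which contradicts $\|f\|=1$.
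\end{proof}

\subsection{Proof of Theorem \ref{thm:siegel}}
\emph{Step 1: the map to $\CA^*$.} The modification at the leg defines a vector bundle on $\Sht$, which is the Lie algebra for the shtuka of a $p$-divisible group. Let $\omega$ be the inverse of its determinant. Choose modular forms $s_0,\dots,s_d$ of some weight $w$ which embed $\CA^*$ in $\mathbb P^d_{\Z_p}$.

Let $T\to\Sht$ be strictly totally disconnected, and trivialize $\omega$ on $T$. By (S1), the $s_i$ become elements of $\CO^\sharp(\CF_T^\circ)$. We claim that
\[\CO^\sharp(\CF_T^*)=\CO^\sharp(\CF_T^\circ).\]
Choose $\varpi$ with $\varpi^\sharp\mid p$, and consider
\[\CO^{\sharp+}(\CF_T^*)/\varpi^\sharp\to\CO^{\sharp+}(\CF_T^\circ)/\varpi^\sharp\hookrightarrow(\CO^+/\varpi)(\CF_T^\circ).\]
The composite is an almost isomorphism by (S2). So the first map is one too, and the claim follows by completeness. Thus the $s_i$ extend uniquely to sections of $\omega^w$ on $\CF^*$, and these satisfy the equations of $\CA^*$.

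We check on fibers over $\Sht$ that they have no common zero. In characteristic zero, the identification of $\pi_{HT}^*\omega$ with the Hodge bundle extends over the minimal compactification \cite[Section III.3]{Sch15}. By uniqueness, the extended sections are the pullbacks of the $s_i$ from $\Sh_K^*$. In characteristic $p$, their pullbacks along the surjection $\nu$ agree with the pullbacks of the $s_i$ along $Y_x\to\CA^{*,\Diamond}$. This follows from Lemma \ref{lem:H}(1) and Proposition \ref{prop:fiber}. In neither case is there a common zero.

We obtain a map $\rho:\CF^*\to\CA^{*,\Diamond}$. It extends the inclusion of $\CA^\diamond$ and the projection on the generic fiber, and $\rho\circ\nu$ is induced by $\CA^\tor\to\CA^*$.

\emph{Step 2: bijectivity.} The map $(\CF^*)^c\to\CA^{*,\Diamond}$ is proper, and it is an isomorphism on generic fibers. So we must show that a geometric point $y\in\CA^*(C)$ of characteristic $p$ has exactly one preimage up to isomorphism.

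Let $P\subset\CA^\tor_C$ be the fiber over $y$. By Lemma \ref{lem:H}(2), all geometric points of $P^\Diamond$ have the same shtuka $x$. Hence the preimage $\widetilde P\subset Y_x$ of $P^\Diamond$ is a torsor under the profinite group $\Aut(x)$. The points of $\nu(\widetilde P)$ lie over $y$. Conversely, let $z$ be a point over $y$, with shtuka $x'$. By Proposition \ref{prop:fiber} it lifts to $Y_{x'}$, and the lift lies over $P$. So $x'\cong x$, and $z$ is isomorphic to a point of $\nu(\widetilde P)$.

Since $\CF_x^*$ is affinoid, $\nu$ is constant on each component of $\widetilde P$ by Lemma \ref{lem:constant}. Since $P$ is connected, $\Aut(x)$ permutes these components transitively. So $\nu(\widetilde P)$ is a single $\Aut(x)$-orbit, and all its points are isomorphic in $\CF^*$.

Thus $\CF^*$ is modeled by $\CA^*$. The preimage of $\CA^\diamond$ is $\CF^\circ$ by (S1). The boundary of $\CA^*$ is flat over $\Z_p$, so the preimage of $\CA^\Diamond$ is $\CF$ by Lemma \ref{lem:boundary}.

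\emph{Step 3: automorphisms.} A point of $\CA^\Diamond$ is locally an $R^{\sharp+}$-point of $\CA^\tor$ at which the $q_i$ are invertible in $R^\sharp$. The $q_i$ have compatible $p$-power roots v-locally, and two choices differ by a unique system of roots of unity. So the point lifts to $\CA_\infty$ v-locally, uniquely up to unique isomorphism. Hence $\CH$ defines a map $\pi:\CA^\Diamond\to\Sht$.

On the generic fiber, $\pi$ is the Hodge--Tate period map. Indeed $T_p\CH=T_pA$, and both Hodge--Tate filtrations are induced from $\widetilde B[p^\infty]$ \cite[Proposition III.3.1]{Sch15}. So $\pi\circ\rho$ and the projection $\CF\to\Sht$ are isomorphic on $\CF_\eta$. The diagonal of $\Sht$ is integral, so by Theorem \ref{thm:ext} they are isomorphic on $\CF$. The first map kills all automorphisms, and the second is $0$-truncated. Hence $\CF$ is a sheaf.\qed

\section{Integral models of abelian type}\label{sec:ab}

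\subsection{Representability}
\begin{theorem}\label{thm:rep}
Let $(G,X)$ be of abelian type, $\G$ parahoric and $K^p$ any compact open subgroup. Then $\CF_K^*$ is modeled by a scheme $\sX_K^*$. With $\sX_K$ as in Lemma \ref{lem:boundary}, the preimages of $\sX_K^\diamond$ and $\sX_K^\Diamond$ are $\CF_K^\circ$ and $\CF_K$.
\end{theorem}
\begin{proof}
Consider a morphism of Shimura data which is of one of the two kinds in Proposition \ref{prop:change} at $p$. The induced map factors as
\[\CF_K^*\to\Igs'^*_{K'^p}\times_{\Bun_{G'}}\Sht_{\G,\mu}\to\CF'^*_{K'}.\]
The first arrow is integral by Corollary \ref{cor:igsstar}, and the second is quasi-integral. So Proposition \ref{prop:alg} applies to the composite.

\emph{Step 1: Hodge type, with $K^p$ small.} By \cite[Section 1.3.2]{KMS} and Zarhin's trick, there is a Hodge embedding $G\subset\mathrm{GSp}_{2g}$ with $g\ge2$ such that $G(\breve\Q_p)\cap\mathrm{GSp}_{2g}(\breve\Z_p)$ is the stabilizer of a point of the extended building whose parahoric is $\G$. This group contains $\G(\breve\Z_p)$ with finite index. Suppose that $K^p$ lies in a principal congruence subgroup of level at least $3$. By Theorem \ref{thm:siegel} and Proposition \ref{prop:alg}(1), $\CF_K^*$ is modeled by the normalization of $\CA^*$ in $\Sh_K^*$. The map from $\CF_K$ to $\CA^\Diamond$ is integral, so $\CF_K$ is a sheaf.

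\emph{Step 2: adjoint groups.} Let $G$ be adjoint, and choose $(G_1,X_1)$ of Hodge type with adjoint datum $(G,X)$. An element $\gamma\in G(\Af)$ induces an isomorphism $\CF^*_{\gamma^{-1}K\gamma}\cong\CF_K^*$. Here $\gamma^p$ acts on the Igusa stacks, and $\gamma_p$ identifies the stacks of shtukas for the two conjugate parahorics over $\Bun_G$.

Let $K_\gamma\subset G_1(\Af)$ be a level as in Step 1 which maps into $\gamma^{-1}K\gamma$ and belongs to the same facet at $p$. For a suitable finite set of elements $\gamma$, the quasi-integral map
\begin{equation}\label{eq:cover}
\coprod_\gamma\CF^*_{K_\gamma}(G_1,X_1)\to\CF_K^*
\end{equation}
is finite and surjective on coarse generic fibers. So $\CF_K^*$ has a model by Proposition \ref{prop:alg}(2).

\emph{Step 3: the general case.} Apply Proposition \ref{prop:alg}(1) to $G\to G^\ad$. We find that $\CF_K^*$ is modeled by the normalization of the adjoint model in $\Sh_K^*$.

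The preimage of $\sX_K^\Diamond$ is given by Lemma \ref{lem:boundary}. It remains to compare $\CF_K^\circ$ with the preimage of $\sX_K^\diamond$. Both are compatible with pullback along the maps in the three steps. For $\sX_K^\diamond$, this holds because the maps of models are finite. For $\CF_K^\circ$, recall that the good reduction locus is the unique quasi-compact open whose classical points are the potentially crystalline ones \cite{IM}. This condition is unaffected by a morphism with central kernel. The two substacks agree in the Siegel case, and \eqref{eq:cover} is surjective on geometric points. So they agree in all cases.
\end{proof}

\subsection{Automorphisms}
\begin{lemma}\label{lem:finite}
If $G$ is adjoint, every geometric point of $\CF_K$ has a finite automorphism group.
\end{lemma}
\begin{proof}
Let $Z\to\CF_K$ be the restriction of \eqref{eq:cover}. The source is a sheaf, so this map is integral by Lemma \ref{lem:coarse}(2). It is surjective, and finite \'etale on the generic fiber. Passing to an open and closed part of $\CF_K$, we may assume that it has constant degree $d$ there.

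The $d$-th symmetric power of $Z$, formed in sheaves over $\CF_K$, is integral over $\CF_K$. It has a tautological section on the generic fiber, which extends by Theorem \ref{thm:ext}. The points of $Z$ which occur in the extended section form a closed subsheaf containing $Z_\eta$. By density this subsheaf is $Z$. So each geometric fiber of $Z\to\CF_K$ has at most $d$ points. As $Z$ is a sheaf, the automorphism group of a point acts freely on its fiber.
\end{proof}

To rule out automorphisms of finite order, we realize them as Hecke operators with a fixed point in characteristic zero. This requires enlarging the group by Weil restriction, as in the construction of Piatetski-Shapiro. The use of special points below is in the spirit of \cite[Section 1.1]{KMS}.

\begin{lemma}\label{lem:fixed}
Let $G$ be an adjoint group over $\Q_p$, and let $a$ be an automorphism of finite order of $\CE\in\Bun_{G,\mu^{-1}}(C)$. Then there is a finite extension $L/\Q_p$ with the following property. Put $G'=\mathrm{Res}_{L/\Q_p}G_L$, and let $\mu'$ be the image of $\mu$. There are $w\in\Gr_{G',\mu'^{-1}}(C)$ and an element $g\in G'(\Q_p)$ of finite order fixing $w$, such that the Beauville--Laszlo map sends $(w,g)$ to the pushout of $(\CE,a)$.
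\end{lemma}
\begin{proof}
Write $\CE=\CE_b$. The group $\Aut(\CE_b)$ is a semidirect product of $G_b(\Q_p)$ with an iterated extension of $\Q_p$-vector spaces \cite[Proposition III.5.1]{FS}. So after conjugation we have $a\in G_b(\Q_p)$.

Pushout to $G'$ is pullback to the Fargues--Fontaine curve for $L$. Once $G_L$ is split, a further extension of $L$ multiplies the Newton and Kottwitz invariants by its degree. The group $\pi_1(G)$ is finite. So for large $L$ the bundle is induced from a line bundle by a cocharacter $\lambda$, and $a$ is an $L$-point of the centralizer of $\lambda$. Since $a$ is semisimple, we may enlarge $L$ so that $a$ and $\lambda$ lie in a split maximal torus $T\subset G_L$. Then the pushout of $\CE$ comes from a bundle under $T'=\mathrm{Res}_{L/\Q_p}T$, whose class in $B(T')=X_*(T)$ we again call $\lambda$. The automorphism is given by an element $g\in T'(\Q_p)$.

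Write $\mu'^{-1}=(\mu_\tau)$, with one dominant minuscule $\mu_\tau\in X_*(T)$ for each embedding $\tau:L\to\overline\Q_p$. The pushout lies in $\Bun_{G',\mu'^{-1}}$. This means that $\sum_\tau\mu_\tau-\lambda_{\mathrm{dom}}$ is a sum of positive coroots. Hence $\lambda$ is a weight of the representation $\bigotimes_\tau V_{\mu_\tau}$ of the dual group. The weights of a minuscule representation form one Weyl orbit, so $\lambda=\sum_\tau v_\tau\mu_\tau$ for some Weyl group elements $v_\tau$.

Choose an untilt of $C$ over $\overline\Q_p$. The cocharacter $(v_\tau\mu_\tau)$ of $T'$ defines a point $w$ of $\Gr_{T'}$ which lies in $\Gr_{G',\mu'^{-1}}$. It is fixed by $T'(\Q_p)$, and its $T'$-bundle has class $\lambda$.
\end{proof}

\begin{prop}\label{prop:inertia}
If $K^p$ is neat, every geometric point of $\CF_K$ has automorphism group $Z_K$.
\end{prop}
\begin{proof}
Let $z$ be such a point, with shtuka $x$ and bundle $\CE$. Lift its image in $\Igs_{K^p}$ to a point $t$ of the fiber $\Igs_\CE$ of $\Igs$ over $\CE$. Then $\Aut(z)$ consists of the $a\in\Aut(x)\subset\Aut(\CE)$ such that $at=kt$ for some $k\in K^p$.

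We use the following consequence of Theorem \ref{thm:igs}. If $\CE$ is the image of $w\in\Gr(C)$, then $\Igs_\CE=\pi_{HT}^{-1}(w)$. If moreover $g\in G(\Q_p)$ fixes $w$, then the induced automorphism of $\CE$ acts on this fiber as the Hecke operator $g$.

Let $a\in\Aut(z)$. Its image $a^\ad$ has finite order by Lemma \ref{lem:finite}. Apply Lemma \ref{lem:fixed} to $a^\ad$ to obtain $L$, $w$ and $g$. Choose a totally real field $F$ with $F\otimes\Q_p=L$, and put $G'=\mathrm{Res}_{F/\Q}G^\ad_F$. Let $X'$ be the conjugacy class containing the image of $X$. The datum $(G',X')$ is adjoint. It is of abelian type, since its simple factors have the same types as those of $G^\ad$.

By functoriality and the previous paragraph, the element $(g,k^{-1})\in G'(\Af)$ fixes a point of the infinite level Shimura variety of $G'$. Its fixed locus is a nonempty closed subscheme, so it has a complex point in
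\[G'(\Q)\backslash X'\times G'(\Af).\]
Hence $(g,k^{-1})$ is conjugate to an element of $G'(\Q)$. This element has finite order because $g$ does, and it is neat because $k$ is. So it is trivial, and $a^\ad=1$.

Thus $a$ is a section of $Z_G$ over the Fargues--Fontaine curve, that is, $a\in Z_G(\Q_p)$. Such an element preserves $x$ exactly when it lies in $K_p$. It fixes every $w\in\Gr(C)$, so it acts on the fibers of $\Igs_{K^p}$ through its Hecke action on $\CS_{K^p}$. An element of $K_p$ acts trivially on $\CS_{K^p}$ if it lies in $Z_K$, and has no fixed point otherwise.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (1) is Corollary \ref{cor:igsstar}. By Theorem \ref{thm:rep} and Proposition \ref{prop:inertia}, parts (2) and (3) hold with $\sX_K\subset\sX_K^*$ in place of $\sS_K\subset\sS_K^*$. Here $\rho$ is unique because the generic fiber is dense. The map from $\ul{Z_K}\times\CF_K$ to the inertia stack is an isomorphism because it is proper and bijective on geometric points. Part (4) follows from the functoriality of $\Igs^*_{K^p}$, of the stacks of shtukas, and of models.

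It remains to identify the schemes, and for this we recall how the canonical models are constructed. In Hodge type they are the normalizations of $\CA$ and $\CA^*$ along an embedding as in Step 1 of the proof of Theorem \ref{thm:rep}, see \cite{PR}, \cite{DHKZ0}, \cite{Mad}. In abelian type they are built from components of such models, for a datum of Hodge type with the same adjoint datum and for the corresponding parahorics. The operations used are Hecke translation, normalization in finite covers and quotients by finite groups, all over the adjoint Shimura variety, see \cite{DY}, \cite{Wu}, \cite{MW}.

By Step 1, the canonical models of Hodge type agree with ours. By Step 3, they are therefore normalizations of our adjoint models. Each of the operations above preserves this property. So every canonical model is the normalization of our adjoint model in its generic fiber. By Step 3 again, $\sS_K^*=\sX_K^*$ and $\sS_K=\sX_K$.\qed

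\begin{remark}
Suppose that $Z_G$ is cuspidal. By Propositions \ref{prop:scheme} and \ref{prop:compact}, an extension of the universal shtuka from $\Sh_K^\Diamond$ to $\sS_K^\Diamond$ is unique up to unique isomorphism. So the projection $\sS_K^\Diamond\to\Sht_{\G,\mu}$ in Theorem \ref{main} is the map of \cite[Corollary B]{MW}.
\end{remark}

\subsection{Newton stratification}
We conclude with a Mantovan product formula for $\sS_K^*$. Base change everything to $\Spd\overline\F_p$, and let $b\in B(G,\mu^{-1})$. Let $\Igs^*_{K^p,b}$ and $\mathcal M_b$ be the fibers of $\Igs^*_{K^p}$ and $\Sht_{\G,\mu}$ over the point $\CE_b$ of $\Bun_G$. Thus $\mathcal M_b$ is the integral local Shimura variety. Both fibers carry an action of $\widetilde G_b=\ul{\Aut}(\CE_b)$.

\begin{cor}
In the situation of Theorem \ref{main}, the sheaf quotients
\[(\Igs^*_{K^p,b}\times\mathcal M_b)/\widetilde G_b,\qquad b\in B(G,\mu^{-1}),\]
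are subsheaves of $\sS_K^{*,\Diamond}$, and every geometric point lies in exactly one of them.
\end{cor}
\begin{proof}
The stratum of $\Bun_G$ labeled by $b$ is the classifying stack of $\widetilde G_b$ \cite[Theorem III.0.2]{FS}. Its preimage in $\CF_K^*$ is therefore the stack quotient of the displayed product. Now pass to coarse quotients and apply Theorem \ref{main}(2).
\end{proof}

\end{document}
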